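\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\bd}{{\bf d}}
\newcommand{\bp}{{\bf p}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

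\begin{document}

\title{The Plateau problem for constant mean curvature surfaces of arbitrary genus in Euclidean 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of the results}

One of the oldest questions about surfaces of constant mean curvature in $\R^3$ asks for which numbers $H$ a given closed curve bounds such a surface. Variational methods give a solution when $H$ is small relative to the size of the curve, and a conservation law rules out solutions when $H$ is large. In general a gap separates these two ranges. The purpose of this paper is to close it. We prove that, if the genus is not prescribed, the conservation law is the only obstruction. The proof is a gluing construction whose starting point is the connected sum theorem of Mazzeo, Pacard and Pollack \cite{MPP1}.

Mean curvature will be the sum of the principal curvatures, signed so that the unit sphere with its outward normal has $H=2$. Let $\Gamma\subset\R^3$ be a smooth, compact, embedded, oriented curve without boundary, not necessarily connected. We say that $\Gamma$ {\it bounds an $H$-surface} if it is the oriented boundary of a compact oriented surface which is smoothly immersed up to the boundary and has constant mean curvature $H$.

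For a Killing field $Y$ of $\R^3$, let $Y^\perp$ be its component normal to $\Gamma$ and put
\[
a_\Gamma(Y)=\int_S\la Y,\nu\ra ,
\]
where $S$ is any oriented surface with boundary $\Gamma$ and $\nu$ is its normal. Since $\dv Y=0$, this does not depend on $S$. If an $H$-surface with boundary $\Gamma$ has outward conormal $\eta$, the first variation formula gives the balancing law
\begin{equation}\label{eq:bal}
\int_\Gamma\la Y,\eta\ra+H\,a_\Gamma(Y)=0\qquad\mbox{for every Killing field }Y.
\end{equation}
Hence $|H|$ cannot exceed the following elementary invariant of the curve.

\begin{definition}
The {\bf critical mean curvature} of $\Gamma$ is
\[
H_\Gamma=\inf\left\{\frac{1}{|a_\Gamma(Y)|}\int_\Gamma|Y^\perp|\ :\ Y\mbox{ a Killing field},\ a_\Gamma(Y)\neq0\right\}\in(0,\infty].
\]
\end{definition}

\begin{theorem}\label{th:1}{\bf (Plateau problem)}
If $0<|H|<H_\Gamma$, then $\Gamma$ bounds connected $H$-surfaces of arbitrarily large genus. If $|H|>H_\Gamma$, then $\Gamma$ bounds no $H$-surface.
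\end{theorem}

\begin{remark}
The case $H=0$ is covered by \cite{HS}. So the set of all $H$ for which $\Gamma$ bounds an $H$-surface is an interval with endpoints $\pm H_\Gamma$. We do not decide when the endpoints belong to it. At an endpoint, (\ref{eq:bal}) forces $\eta=\pm Y^\perp/|Y^\perp|$ for an extremal $Y$, so the problem is overdetermined. The surfaces we construct are immersed, not embedded, and we have no bound on their genus.
\end{remark}

\begin{remark}
If $\Gamma$ bounds a plane domain $\Omega$, then $H_\Gamma=\inf\int_\Gamma|\ell|\big/\left|\int_\Omega\ell\right|$, the infimum being over affine functions $\ell$. When $\Gamma$ and $\Omega$ have the same centroid, as for an ellipse, this equals ${\rm Length}(\Gamma)/{\rm Area}(\Omega)$. For these curves the nonexistence theorem of Heinz \cite{He2} is therefore sharp. At the other extreme, take concentric coplanar circles of radii $3$, $4$ and $5$, with the largest oriented opposite to the others. Then $a_\Gamma=0$, so these circles bound an $H$-surface for every $H$.
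\end{remark}

The same construction shows that being part of a closed surface imposes no local restriction which survives passage to the limit.

\begin{theorem}\label{th:2}{\bf (Approximation by closed surfaces)}
Let $S_0$ be a compact oriented immersed surface of constant mean curvature $H\ne0$, each component of which has nonempty boundary. Then there are closed connected immersed surfaces of constant mean curvature $H$ containing subdomains which converge to $S_0$ in $C^1$, and smoothly away from $\del S_0$.
\end{theorem}

Both results follow from one gluing theorem. From now on we scale so that $H=2$, and CMC means that $H\equiv2$.

\begin{definition}\label{de:bal}
A compact connected oriented immersed surface $S$ with boundary $\Gamma$ is {\bf balanced} if its conormal satisfies (\ref{eq:bal}) with $H=2$, and every Killing field which is tangent to $S$ along $\Gamma$ is tangent to $\Gamma$. We allow $\Gamma$ to be empty, in which case both conditions are vacuous.
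\end{definition}

No assumption is made here on the mean curvature $H_S$ of $S$.

\begin{theorem}\label{th:3}{\bf (Gluing theorem)}
Let $S$ be balanced, and let $U\subset S$ be a nonempty open set with smooth boundary which contains $\Gamma$ and the set $\{H_S\neq2\}$. For every $\e>0$ there is a compact connected oriented immersed CMC surface $\Sigma$ with the following properties:
\begin{enumerate}
\item $\del\Sigma=\Gamma$, and the genus of $\Sigma$ is at least $1/\e$.
\item There are finitely many disjoint discs in $U$, of total area less than $\e$, such that $\Sigma$ contains a normal graph of $C^1$ norm less than $\e$ over their complement in $S$.
\end{enumerate}
\end{theorem}

The existence theory goes back to Heinz \cite{He1}, Wente \cite{W}, Hildebrandt \cite{Hi} and Steffen \cite{St}, and second solutions were found by Brezis and Coron \cite{BC}. These results require $H$ to be small in terms of the radius of the curve, its spanning area, or a similar quantity. The use of translations in (\ref{eq:bal}) as an obstruction is due to Heinz \cite{He2}; for the general balancing law see \cite{KKS}. For a circle, Theorem~\ref{th:1} is contained in the work of Kapouleas \cite{K2}, who also built closed CMC surfaces of high genus out of spheres and Delaunay surfaces. Discs bounded by a circle have recently been shown to be planar discs or spherical caps \cite{E,MN}, so the flexibility in Theorem~\ref{th:3} depends on letting the topology vary. We know of no earlier converse to (\ref{eq:bal}) for general curves.

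The connected sum of \cite{MPP1} joins two nondegenerate surfaces by one small catenoidal neck, after perturbing each by a multiple of the Green function of its Jacobi operator. The result is close to the summands, and its boundary is a displaced copy of theirs. In our situation $S$ is far from being CMC, no nondegeneracy is assumed, and the boundary may not move. We attach about $1/t$ necks of size $t$, each leading to half of a Delaunay surface. As $t\to0$ their Green functions add up to a finite effect, and can cancel an arbitrary error $H_S-2$. This gives a CMC surface with boundary $\Gamma$ and many Delaunay ends. We then close up the ends in a very large framework whose bars are Delaunay surfaces and whose joints are nearly round spheres. This is possible because $S$ is balanced.

The closing problem has no free continuous parameters, and each bar must consist of a whole number of periods. Moreover, the forces carried by the ends need not be coordinates on the moduli space. We deal with this by working at a point where the force map has constant rank, and by choosing the size of the framework with Kronecker's theorem.

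Several of our tools are borrowed. The analysis of a half-Delaunay surface by its Cauchy data, and its attachment at a point, follow \cite{MP,MPP1,MPP2}. Balanced graphs of spheres are due to Kapouleas \cite{K1}, who also used large numbers of catenoidal necks in doubling constructions \cite{K3}. Spheres with several small Delaunay ends appear in \cite{K1,T}. The deformation theory and its Lagrangian structure come from \cite{KMP}, and end-to-end gluing from \cite{R,JP}. The quadratic form in \S\ref{se:frame} is the stiffness of a prestressed framework, cf.\ \cite{CW}. We prove the versions of these results that we need.

The paper is arranged as follows. Half-Delaunay surfaces are studied in \S\ref{se:del}, and deformations of surfaces with Delaunay ends in \S\ref{se:def}. In \S\ref{se:load} we show how an end replaces a concentrated error in the mean curvature, and in \S\ref{se:blocks} we use this to construct the central surface and the joints. The framework is designed in \S\ref{se:frame}. Theorem~\ref{th:3} is proved in \S\ref{se:match}, and Theorems~\ref{th:1} and \ref{th:2} in \S\ref{se:appl}.

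\section{Notation}

The Jacobi operator of a CMC surface is $\cL=\Delta+|A|^2$, and a variation with normal component $v$ changes the mean curvature by $-\cL v$. For a Killing field $Y$ we write $\nu_Y=\la Y,\nu\ra$. Let $\fk$ be the space of Killing fields tangent to $\Gamma$, and let $\fm$ be a complement of $\fk$. Thus $\fm=0$ if $\Gamma$ is empty. Otherwise $\fk=0$, unless $\Gamma$ consists of coaxial circles. In all cases $a_\Gamma$ vanishes on $\fk$.

The {\it flux} of a surface through an oriented boundary curve $C$ is
\[
\Phi_C(Y)=\int_C\la Y,\eta\ra+2\,a_C(Y).
\]
The flux through $\Gamma$ vanishes on $\fk$, so we regard it as an element of $\fm^*$. For any compact surface $\Sigma$,
\begin{equation}\label{eq:flux}
\Phi_{\del\Sigma}(Y)=-\int_\Sigma(H-2)\,\nu_Y .
\end{equation}
Consider a variation of a CMC surface with normal component $v$. Cutting it off away from $C$ and differentiating (\ref{eq:flux}) gives
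\begin{equation}\label{eq:dflux}
\dot\Phi_C(Y)=\int_C(\nu_Y\,\del_\eta v-v\,\del_\eta\nu_Y).
\end{equation}

For $0<|\tau|\le1/16$, the Delaunay surface $D_\tau$ is conformally parametrized by $(\rho(s)\cos\theta,\rho(s)\sin\theta,z(s))$, where $\rho$ is a nonconstant periodic function and
\begin{equation}\label{eq:del}
\rho'^2+z'^2=\rho^2,\qquad z'=\rho^2+\tau .
\end{equation}
It is an unduloid if $\tau>0$ and a nodoid if $\tau<0$. One has
\[
\rho^2\cL=\del_s^2+\del_\theta^2+q,\qquad q=2\rho^2+2\tau^2\rho^{-2},
\]
and (\ref{eq:del}) gives $0<q\le2+4|\tau|\le9/4$ and $|q'|\le2q$. The {\it necks} are the circles on which $\rho$ is least, and they lie in planes of symmetry. Let $y_-<y_+$ be the roots of $(y+\tau)^2=y$. Consecutive necks are at distance
\[
P(\tau)=2y_+^{1/2}\,{\sf E}+2\tau\,y_+^{-1/2}\,{\sf K},
\]
where ${\sf E}$ and ${\sf K}$ are the complete elliptic integrals with complementary modulus $|\tau|/y_+$. Hence $P$ is analytic for $\tau\neq0$, and as $\tau\to0$
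\begin{equation}\label{eq:period}
P(\tau)\to2,\qquad P'(\tau)=2\log(1/|\tau|)+O(1).
\end{equation}

A {\it half-Delaunay surface} is the image of a set $\{s\ge s_0\}$ under a rigid motion. If the motion takes $e_3$ to $\bd$, we call $F=\tau\bd$ its {\it force}. We denote by $X$ the centre of one of its necks. Once the sign of $\tau$ is fixed, the pair $(F,X)$ determines the Delaunay surface. By (\ref{eq:del}), the flux through a cross-section, with conormal in the direction of increasing $s$, is
\begin{equation}\label{eq:endflux}
Y\longmapsto2\pi\la Y(X),F\ra .
\end{equation}

We fix $\delta=5/4$. The space $\cE^j$ consists of the functions on $[0,\infty)\times S^1$ for which $\sup_s e^{\delta s}\|w\|_{C^{j,1/2}([s,s+1]\times S^1)}$ is finite. The same notation is used on surfaces with such ends, and functions in $\cE^2$ are called {\it decaying}. The projection of a function on $S^1$ onto the Fourier modes $|n|\geq2$ is $\pi''$.

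Finally, $t>0$ is a small parameter, and
\[
r=(t\,|\log t|)^{2/3}.
\]
Thus $t/r\le t^{1/3}$, $r\le t^{1/3}$ and $r=o(\sqrt t)$. Until \S\ref{se:match}, the constants $c$ and $C$ are independent of $t$, and $o(1)$ refers to the limit $t\to0$. On discs and annuli of radius about $r$, we write $\|\cdot\|_r$ for the $C^{2,1/2}$ norm taken after the independent variable has been rescaled by $r$.

\section{CMC surfaces near a half-Delaunay surface}\label{se:del}

\begin{lemma}\label{le:1}
Suppose that $0\le q(s)\le9/4$ and $|q'|\le5$. Then
\[
w\longmapsto\big((\del_s^2+\del_\theta^2+q)w,\ \pi''w(0,\cdot)\big)
\]
is an isomorphism from $\cE^2$ onto $\cE^0\times\pi''C^{2,1/2}(S^1)$. Its inverse is bounded independently of $q$.
\end{lemma}

\pf Subtracting a harmonic extension, we may take the boundary data to be zero. Expand in Fourier series. For $|n|\ge2$ the maximum principle applies, and $e^{-\delta s}/(n^2-61/16)$ is a barrier because $\delta^2+9/4=61/16$. These bounds are summable in $n$. For $|n|\le1$ and a solution of $w''=(n^2-q)w$, the logarithmic derivative of $|(w,w')|$ has modulus at most $|1+n^2-q|/2\le1<\delta$. So the inhomogeneous equation has exactly one solution which is $O(e^{-\delta s})$, obtained by integrating from infinity, and it is uniformly bounded. Schauder estimates complete the proof. \qed

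Fix a smooth radial function $\psi$ on $\R^2$ which vanishes near $0$ and equals $-\log|x|$ for $|x|\ge1/4$. Note that $\int-\Delta\psi=2\pi$. For $\phi\in\pi''C^{2,1/2}(S^1)$, let $\phi^*$ be the harmonic function on $|x|\le r$ with boundary values $\phi$.

\begin{proposition}\label{pr:end}
Fix $C_0$ and let $t$ be small. Suppose that $0<|\tau|\le C_0t$, $\pi''\phi=\phi$ and $\|\phi\|_{C^{2,1/2}}\le C_0r^{3/2}$. Then there is a CMC annulus $E(\tau,\phi)$ which is the graph of a decaying function over a half-Delaunay surface with force $\tau e_3$. A collar of its boundary is the vertical graph, over $r/4\le|x|\le r$, of a function
\[
h^E=\tau\psi(x/r)+\phi^*+\gamma .
\]
Moreover:
\begin{enumerate}
\item $\pi''h^E=\phi$ on $|x|=r$, and $\|h^E\|_r\le Cr^{3/2}$.
\item On $r/4\le|x|\le r/2$ we have $\|\gamma\|_r\le t^{6/5}$ and $\|D_\phi\gamma\|\le t^{1/5}$.
\item $h^E$ is continuous in $(\tau,\phi)$, and $E(\tau,\phi)$ is smooth in $\phi$. Every decaying Jacobi field on $E(\tau,\phi)$ is induced by a variation of $\phi$.
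\end{enumerate}
\end{proposition}

\pf Normalize $D_\tau$ by $\rho(0)=r$, $\rho'(0)<0$ and $z(0)=0$. Since $|\rho'|\le\rho$, we have $re^{-s}\le\rho\le re^s$ for $s\geq0$. Therefore
\begin{equation}\label{eq:q}
q\le C\min(1,t^{2/3}e^{2s})\le Ct^{1/4}e^{3s/4}.
\end{equation}
On $0\le s\le3$, (\ref{eq:del}) gives, with all derivatives,
\[
\rho=re^{-s}(1+O(t^{2/3})),\qquad z=-\tau\log(\rho/r)+O(t^{5/4}),\qquad\nu=e_3+O(t^{1/3}).
\]
As in \cite{MPP1}, we take graphs in the direction of a rotationally invariant field which equals $e_3$ for $s\le2$ and $\nu$ for $s\ge3$. The graph of $w$ is CMC exactly when
\[
(\del_s^2+\del_\theta^2+q)w=Bw+Q(w).
\]
Here $B$ is linear, supported in $s\le3$, and of norm $O(t^{1/3})$, while $Q$ vanishes to second order.

After dilation by $1/\rho(s)$, the piece $[s,s+1]\times S^1$ has uniformly bounded geometry. So $Q(w)$ is bounded there by $C/\rho$ times the square of the local norm of $w$. Since $\rho\ge re^{-s}$ and $\delta>1$, the map $Q:\cE^2\to\cE^0$ has Lipschitz constant $O(r^{1/2})$ on balls of radius $O(r^{3/2})$.

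Let $w_\phi=\sum\phi_ne^{-|n|s+in\theta}$. By (\ref{eq:q}), $\|qw_\phi\|_{\cE^0}\le Ct^{1/4}\|\phi\|$. Lemma~\ref{le:1} and the contraction mapping principle now give a solution with $\pi''w(0,\cdot)=\phi$, such that
\[
\|w-w_\phi\|_{\cE^2}\le Ct^{1/4}\|\phi\|,\qquad\|D_\phi(w-w_\phi)\|\le Ct^{1/4}.
\]
Passing to the variable $x$ gives (1) and (2). The linearized equation at $w$ is a small perturbation of the one in Lemma~\ref{le:1}, so a decaying solution of it is determined by $\pi''$ of its boundary values. Continuity in $\tau$ follows on rescaling $s$ to keep the period of $\rho$ fixed. This gives (3). \qed

\section{Deformations of surfaces with Delaunay ends}\label{se:def}

\begin{definition}
A {\bf block} is a connected oriented immersed CMC surface consisting of a compact core and $k\geq1$ ends, each of which is the normal graph of a decaying function over a half-Delaunay surface. Its boundary is either empty (and then we take $\fm=0$) or a congruent copy of $\Gamma$ through which the flux vanishes.

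A block is {\bf nondegenerate} if, whenever $v$ is a decaying Jacobi field, $Y\in\fm$ and $v=\nu_Y$ on the boundary, we have $v=0$ and $Y=0$.
\end{definition}

We parametrize the surfaces near a block by three kinds of data: the values $(F,X)\in\R^{3k}\times\R^{3k}$ for the ends, an element $\xi\in\fm$, and a function $w\in\cE^2$ vanishing on the boundary.

On an end, let $w_0$ be the original graph function. We take the normal graph of $w_0+w$ over the half-Delaunay surface with the new data. This surface is parametrized using a frame depending smoothly on $\bd$, and with $s$ rescaled so that the period of $\rho$ does not change. On the core we take the normal graph of $w$, and move it by $\exp\xi$ near the boundary. These definitions are joined by cutoff functions on fixed compact annuli.

Let $\cH(F,X,\xi,w)\in\cE^0\times\fm^*$ consist of the function $H-2$ and the flux through the boundary, pulled back by $\exp\xi$. Far out on an end, $H-2=\cN_\tau(w_0+w)$. Here $\cN_\tau(0)=0$, and the coefficients of $\cN_\tau$ are periodic in $s$ with a fixed period and smooth in $\tau$. Hence $\cH$ is a smooth map. The next result is a version of the theory of \cite{KMP}.

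\begin{proposition}\label{pr:def}
At a nondegenerate block, $\cH$ is a submersion. Nearby, $\cH^{-1}(0)$ is a manifold of dimension $3k$, and $(F,X)$ immerses it as a Lagrangian submanifold for the form $\sum dF\wedge dX$.
\end{proposition}

\pf We first show that the derivative of $H-2$ with respect to $w$ is Fredholm of index $-3k$. Up to positive factors and sign it is $\cL$, which on each end is $\del_s^2+\del_\theta^2+q$ plus terms tending to zero. Join it by a segment to the Laplacian of a metric which is cylindrical on the ends. Lemma~\ref{le:1} supplies a parametrix on the ends for every operator on this segment, so all of them are Fredholm. For the Laplacian, fill in the $k$ punctures conformally. The Dirichlet problem on the resulting compact surface has index zero. Since $1<\delta<2$, a solution lies in $\cE^2$ exactly when its value and gradient vanish at each puncture. This proves the claim, and it follows that $D\cH$ has index $3k$.

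By nondegeneracy, $\ker D\cH$ injects into the space $\R^{6k}$ of variations $(\dot F,\dot X)$. We show that its image is isotropic. Let $v$ and $v'$ be the normal components of two elements of the kernel, and apply Green's formula to them.

On the boundary write $v=\nu_Y+v_0$ and $v'=\nu_{Y'}+v_0'$, where $v_0$ and $v_0'$ vanish. By (\ref{eq:dflux}), the boundary term is the variation of $\Phi(Y')$ along $v$ minus the variation of $\Phi(Y)$ along $v_0'$. Both are zero, since $v$, $v'$ and all rigid motions preserve the vanishing of the flux.

The term from an end converges to a skew form in $(\dot F,\dot X)$ and $(\dot F',\dot X')$. If the second variation comes from a Killing field, then (\ref{eq:dflux}) and (\ref{eq:endflux}) show that this form equals $2\pi(\la\dot F,\dot X'\ra-\la\dot F',\dot X\ra)$. Such variations span a hyperplane in $\R^6$, so this formula holds in general.

The image is therefore isotropic, and $\dim\ker D\cH\le3k$. As the index is $3k$, the map $D\cH$ is onto. The same computation gives isotropy at the nearby zeros of $\cH$. \qed

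\section{Replacing a concentrated load by an end}\label{se:load}

Let $S$ be a compact connected oriented immersed surface with normal $\nu_S$ and boundary $\Gamma$. For a small function $u$, let $S_u$ be its normal graph and $H_u$ the mean curvature of this graph. Set
\[
\cM(u)=(H_u-2)J,\qquad J=\det(I+uA_S).
\]
This is the Euler--Lagrange operator of area minus twice the volume, so it has the form $-\dv a(x,u,\nabla u)+b(x,u,\nabla u)$. In this section and the next, $\|\cdot\|$ is the norm of $C^{1,1/2}(S)$. Let $\cW$ be the space of distributions $\dv G+g$ with $G\in C^{0,1/2}$ and $g\in L^\infty$, with the quotient norm. Then $\cM$ is a smooth map from a neighbourhood of $0$ in $C^{1,1/2}(S)$ to $\cW$.

Write $D\cM(0)=-\cL_S$, so that $\cL_S$ is $\Delta$ plus a smooth potential. By \cite[Chapters 8 and 9]{GT}, $\cL_S$ has index zero under Dirichlet conditions, the inclusion $L^\infty\to\cW$ is compact, and
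\begin{equation}\label{eq:sch}
\|v\|\le C\big(\|\cL_Sv\|_\cW+\|v\|_{C^0}+\|v\|_{C^{1,1/2}(\Gamma)}\big).
\end{equation}

Let $p_j\in S$ be points whose distances from one another and from $\Gamma$ are at least $c\sqrt t$. Let $B_j$ and $B_j^+$ be the closed discs about $p_j$ of radii $r/2$ and $2r$. A {\it load} is a function $\mu=\sum\mu_j$, where $\mu_j$ is continuous and supported in $B_j$. We put $|\mu|=t^{-1}r^2\sup_j\|\mu_j\|_{C^0}$.

\begin{lemma}\label{le:load}
We have $\|\mu\|_\cW\le C|\mu|$. If $|\mu|$ stays bounded as $t\to0$ and $\mu$ converges as a measure to $g$, then $\mu\to g$ in $\cW$.
\end{lemma}

\pf Let $g_j$ be a bump function on the disc of radius $c\sqrt t/3$ about $p_j$, with the same integral as $\mu_j$. Then $|g_j|\le C|\mu|$. Pass from $\mu_j$ to $g_j$ through bump functions with this integral at the dyadic scales $R$ between $r$ and $\sqrt t$. Each difference has integral zero and is bounded by $C|\mu|tR^{-2}$. By Bogovskii's solution of the divergence equation, it is the divergence of a field supported at the same scale, with $C^{0,1/2}$ norm at most $C|\mu|tR^{-3/2}$.

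Summing, we get $\mu=\dv G+\sum g_j$. The pieces of $G$ have disjoint supports, so
\[
\|G\|_{C^{0,1/2}}\le C|\mu|\,t\,r^{-3/2}=C|\mu|/|\log t|.
\]
Both statements follow, the second by compactness of $L^\infty\to\cW$. \qed

Fix a small $\e_0>0$. Suppose that $\|u\|\le\e_0$, that $\cM(u)=0$ on $B_j^+\setminus B_j$, and that $t/C_0\le|\tau_j|\le C_0t$. Take Euclidean coordinates centred at the point of $S_u$ over $p_j$, with $e_3$ the normal there. Near this point $S_u$ is the graph of a function $h$ on $|x|\le3r/2$, with $h(0)=0$ and $\nabla h(0)=0$. Thus $|h|\le Cr^{3/2}$, and by interior estimates $\phi=\pi''(h|_{|x|=r})$ has $C^{2,1/2}$ norm at most $Cr^{3/2}$. Let $E_j=E(\tau_j,\phi)$, placed using these coordinates.

We close off the collar of $E_j$ by an auxiliary disc. Let $\lambda$ be a radial cutoff function equal to $0$ for $|x|\le1/4$ and to $1$ for $|x|\ge1/3$. Define
\[
\tilde h=\tau_j\psi(x/r)+\phi^*+\lambda(x/r)\,\gamma\qquad\mbox{on }|x|\le r.
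\]
Then $\tilde h=h^E$ for $|x|\ge r/3$, and $\tilde h$ vanishes to first order at $0$. Let $\tilde H(x)$ be the mean curvature of its graph. We define a function $\cR_j=\cR_j(u,\tau_j)$, supported in $B_j$, by giving it the value $(\tilde H(x)-2)J$ at the point of $S$ which lies under $(x,h(x))\in S_u$.

\begin{lemma}\label{le:repl}
The function $\cR_j$ depends continuously on $(u,\tau_j,p_j)$, and for fixed $t$ it is bounded in $C^{0,1/2}$. It satisfies
\[
|\cR_j|\le C|\tau_j|\,r^{-2},\qquad\frac12\le\frac{1}{2\pi\tau_j}\int_S\cR_j\le2.
\]
If $\cM(u)=\cR_j$ on $B_j^+$, then $h=\tilde h$. In that case the disc $|x|<r/3$ in $S_u$ can be replaced by $E_j$, giving a smooth CMC surface over $B_j^+$ with an end whose force is $\tau_j$ times the normal of $S_u$ over $p_j$.
\end{lemma}

\pf Since $\|\tilde h\|_r\le Cr^{3/2}$, we have $\tilde H=-\Delta\tilde h+O(r^{1/2})$. By Proposition~\ref{pr:end}, on $|x|\le r/3$,
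\[
\tilde H-2=-\tau_jr^{-2}(\Delta\psi)(x/r)+o(tr^{-2}).
\]
The transfer to $S$ changes values and areas by factors $1+O(\e_0)+o(1)$. This proves the estimates, and the continuity is clear.

If $\cM(u)=\cR_j$, the graphs of $h$ and $\tilde h$ have the same mean curvature at each $x$. Hence $d=h-\tilde h$ solves an equation $\dv(a\nabla d)=0$, where $a-I=o(1)$ in $C^{0,1/2}$ after rescaling to the unit disc. On the boundary $\pi''d=0$, so $d$ agrees there with an affine function $d_0$. The rescaled $C^1$ norm of $d-d_0$ is $o(1)$ times that of $d_0$. But $d$ vanishes to first order at $0$. So $d_0=0$, and $d=0$. \qed

We need the linearization of this procedure as well.

\begin{lemma}\label{le:lin}
Suppose that $\cM(u)=\sum\cR_j(u,\tau_j)$ and that $\|u\|\to0$ as $t\to0$. Let $\Sigma$ be the CMC surface obtained by attaching all the ends $E_j$. Let $v$ be a decaying function on $\Sigma$ with $\cL v=g$, where $g$ vanishes on the ends and over the discs $B_j^+$. Then there is a function $\hat v\in C^{1,1/2}(S)$, equal to $v/\la\nu,\nu_S\ra$ outside these discs and nonzero if $v$ is, such that
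\[
\hat v(p_j)=0,\qquad\nabla\hat v(p_j)=0,\qquad\|\cL_S\hat v-Jg\|_\cW=o(1)\,\|\hat v\|.
\]
\end{lemma}

\pf By Proposition~\ref{pr:end}, on $E_j$ the function $v$ is induced by a variation $\dot\phi$, with $\tau_j$ and the coordinates held fixed. The corresponding variation of $\tilde h$ is $\dot h=\dot\phi^*+\lambda\dot\gamma$, which vanishes to first order at $0$. This extends $v$ to a variation of $S_u$, and we let $\hat v$ be the resulting variation of $u$. If $\hat v=0$, then $\dot\phi=0$ and $v=0$.

We have $|\hat v|\le Cr^{3/2}\|\hat v\|$ on $B_j^+$. Interior estimates for the Jacobi equation then give $\|\dot\phi\|_{C^{2,1/2}}\le Cr^{3/2}\|\hat v\|$. Now $D\cM(u)\hat v=-Jg+\dot\mu$, where $\dot\mu$ is a load, namely the variation of $(\tilde H-2)J$ over fixed points of $S$. At fixed $x$, the variation of $\tilde H$ is
\[
-\Delta(\lambda\dot\gamma)+O(r^{-1}\|\dot\phi\|)=O(t^{1/5}r^{-2}\|\dot\phi\|).
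\]
The variations of $J$ and of the point of $S$ under the graph contribute at most $C(|\tilde H-2|+|\nabla\tilde H|)\,|\dot h|\le Cr^{-3/2}\|\dot\phi\|$, which is smaller. Hence $|\dot\mu|\le Ct^{1/5}|\log t|\,\|\hat v\|$. The result follows from Lemma~\ref{le:load}, since $D\cM(u)\to-\cL_S$ in operator norm. \qed

\section{The central surface and the joints}\label{se:blocks}

\begin{proposition}\label{pr:base}
Let $S$ and $U$ be as in Theorem~\ref{th:3}. For small $t$ there is a nondegenerate block with boundary $\Gamma$ and $N$ ends, where $c/t\le N\le C/t$ and $t/C\le|\tau_j|\le Ct$. It is obtained by attaching ends to a graph $S_u$ in discs $B_j^+\subset U$, and $\|u\|\to0$ as $t\to0$.
\end{proposition}

\pf {\it The points.} Triangulate $\overline U$. In area-preserving coordinates on each triangle take the lattice $\sqrt t\,{\mathbb Z}^2$, with signs $\sigma_j=\pm1$ assigned as on a chessboard. Discard the points within $c\sqrt t$ of the edges. Every point of $U$ is then within $C\sqrt t$ of some $p_j$. For either sign, $t\sum_{\sigma_j=\pm1}\delta_{p_j}$ converges to half the area measure of $U$. Let $\beta_j$ be a bump function of integral one supported in $B_j$, with $|\beta_j|\le Cr^{-2}$.

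{\it An invertible operator.} By unique continuation, the Dirichlet eigenvalues of $-\cL_S+\Lambda1_U$ are strictly increasing in $\Lambda$. Fix $\Lambda$ so that this operator is invertible, and set
\[
\cP u=\Lambda t\sum_ju(p_j)\beta_j.
\]
By Lemma~\ref{le:load}, $\cP\to\Lambda1_U$ in the norm of operators from $C^{1,1/2}$ to $\cW$. Decrease $\e_0$ if necessary. By the inverse function theorem, for $g$ in a fixed neighbourhood of $\cM(0)$ in $\cW$, the problem $(\cM+\cP)u=g$, $u|_\Gamma=0$ has a unique solution with $\|u\|\le\e_0$. It is uniformly Lipschitz in $g$.

{\it Parameters for the flux.} For $\xi\in\fm$ choose a smooth function $u_\xi$, linear in $\xi$ and supported in $U$, with $u_\xi=0$ and $\del_\eta u_\xi=\la\xi,\nu_S\ra$ on $\Gamma$. Since $S$ is balanced, $\int_\Gamma\la\xi,\nu_S\ra\la\xi',\nu_S\ra$ is an inner product on $\fm$, and we use it to identify $\fm^*$ with $\fm$. The flux $\Phi(u)$ of $S_u$ through $\Gamma$ then satisfies $\Phi(u_\xi)=\xi+O(|\xi|^2)$.

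Fix a small $\xi_0>0$ and consider $|\xi|\le\xi_0$. The function $g_\xi=\cM(u_\xi)+\Lambda u_\xi$ vanishes outside $U$. Take $M\geq1+\sup|g_\xi|+|\Lambda|\e_0$ and put
\[
m_j(\xi)=t\,(g_\xi(p_j)+\sigma_jM).
\]

{\it The fixed point.} Consider the closed convex set of triples $(\xi,\mu,\tau)$, where $\mu$ is a load and
\[
|\xi|\le\xi_0,\qquad|\mu|\le C_1,\qquad\int\mu_j=0,\qquad\frac{t}{4\pi}\le\sigma_j\tau_j\le Mt .
\]
Given such a triple, solve $(\cM+\cP)u=\sum(\mu_j+m_j(\xi)\beta_j)$ with $u|_\Gamma=0$. By Lemma~\ref{le:load} the right side tends to $g_\xi$ in $\cW$, so $\|u-u_\xi\|\to0$, uniformly on this set. We have
\[
\cM(u)=\sum(\mu_j+m_j'\beta_j),\qquad m_j'=m_j(\xi)-\Lambda t\,u(p_j),\qquad t\le\sigma_jm'_j\le2Mt .
\]
With $\cR_j=\cR_j(u,\tau_j)$, define a new triple by
\[
\tilde\xi=\xi-\Phi(u),\qquad\tilde\mu_j=\cR_j-\Big(\int\cR_j\Big)\beta_j,\qquad\tilde\tau_j=\tau_j\,m_j'\Big/\int\cR_j .
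\]
Here $\tilde\xi=O(|\xi|^2)+o(1)$. By Lemma~\ref{le:repl} we may choose $C_1$ so that, for small $t$, this is a continuous compact map of the set into itself. Schauder's theorem gives a fixed point. There $\Phi(u)=0$, $\int\cR_j=m_j'$ and $\cM(u)=\sum\cR_j$. Also $\xi\to0$, so $\|u\|\to0$. Lemma~\ref{le:repl} now produces the block.

{\it Nondegeneracy.} Let $v$ be a decaying Jacobi field with $v=\nu_Y$ on $\Gamma$, where $Y\in\fm$. For small $t$ we have $|Y|\le C\sup_\Gamma|\nu_Y|$, so it is enough to show that $v=0$. Suppose this fails along a sequence $t\to0$, and normalize so that $\|\hat v\|=1$.

Since $\hat v$ vanishes to first order at every $p_j$, we have $|\hat v|\le Ct^{3/4}$ on $U$. Hence $|Y|\le Ct^{3/4}$. There are no loads within distance $c\sqrt t/2$ of $\Gamma$. Boundary Schauder estimates at the scale $\sqrt t$, together with $\|u\|\to0$, give $\|\nu\|_{C^{1,1/2}(\Gamma)}=o(t^{-3/4})$. So the boundary values of $\hat v$ tend to zero in $C^{1,1/2}(\Gamma)$.

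By Lemma~\ref{le:lin}, a subsequence of the $\hat v$ converges in $C^1$ to a solution of $\cL_Sv=0$ which vanishes on $U$. By unique continuation this solution is zero. Then (\ref{eq:sch}) gives $\|\hat v\|\to0$, a contradiction. \qed

\begin{proposition}\label{pr:joint}
Fix $c_0,C_0>0$ and let $t$ be small. Let $\bd_1,\dots,\bd_k$ be unit vectors at mutual distance at least $c_0$, and suppose that $t/C_0\le|\tau_j|\le C_0t$ and $\sum\tau_j\bd_j=0$. Then there is a nondegenerate block without boundary whose $k$ ends have these parameters $\tau_j$ and forces $\tau_j\bd_j$. On its manifold of deformations, the kernel of $dF$ at this block consists of the translations.
\end{proposition}

\pf By compactness it suffices to consider a sequence $t\to0$ along which $k$ is fixed and the $\bd_j$ converge. Let $S$ be the unit sphere. Then $\cL_S=\Delta+2$, whose kernel is spanned by the components of $\nu_S$. Let $\chi\ge0$ be a nonzero smooth function vanishing near the limits of the $\bd_j$, and put
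\[
\cP u=\chi\,\Big\la\int_S\chi u\,\nu_S,\ \nu_S\Big\ra .
\]
This operator is positive definite on the kernel of $\cL_S$. So $-\cL_S+\cP$ is invertible once $\chi$ has been multiplied by a small constant.

The unknowns are now the points $p_j$ and a load $\mu$ with $|\mu|\le C_1$. Each $p_j$ ranges over a small disc about $\bd_j$, on which we use coordinates centred at $\bd_j$. Loads for different $p_j$ are identified by rotating the sphere. Solve $(\cM+\cP)u=\mu$. As $\mu$ tends to zero as a measure, $\|u\|\to0$. Replace $\mu_j$ by $\cR_j(u,\tau_j)$, and replace $p_j$ by $p_j-\nu(p_j)$, where $\nu(p_j)$ is the normal of $S_u$ over $p_j$ written in the same coordinates. Since $p_j-\nu(p_j)=o(1)$, Schauder's theorem gives a fixed point.

We obtain a surface whose ends have forces $\tau_j\bd_j$, and on which $(H-2)J=-\chi\la Y,\nu_S\ra$ for some $Y\in\R^3$. Apply (\ref{eq:flux}) to the translation $Y$. The total force is zero, so $\int\chi J^{-1}\la Y,\nu_S\ra\la Y,\nu\ra=0$. As $\nu\to\nu_S$, this gives $Y=0$. The surface is therefore CMC.

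Both remaining claims follow from this one: if $v$ is a Jacobi field and $v-\nu_{Y_j}$ is decaying on the $j$th end, with $Y_j\in\R^3$ and $Y_1=0$, then $v=0$. Suppose not. Let $\chi_j$ be fixed cutoff functions with disjoint supports, equal to $1$ near $\bd_j$ and on the $j$th end. Apply Lemma~\ref{le:lin} to $v'=v-\sum\chi_j\nu_{Y_j}$, and normalize so that $\|\hat v'\|+\sum|Y_j|=1$. Away from the $\bd_j$ the function $u$ tends to zero smoothly.

Along a subsequence, $\hat v'+\sum\chi_j\la Y_j,\nu_S\ra$ converges in $C^1$ to a solution of $(\Delta+2)v=0$, that is, to some $\la Y,\nu_S\ra$. Comparing values and gradients at the $p_j$ gives $Y=\lim Y_j$ for every $j$. Hence $Y=0$, all $Y_j\to0$, and $\hat v'\to0$ uniformly. By (\ref{eq:sch}) we get $\|\hat v'\|\to0$, a contradiction. \qed

\section{The framework}\label{se:frame}

We consider finite graphs whose vertices $a$ have positions $Z_a\in\R^3$ and whose edges $e=ab$ carry numbers $\tau_e\neq0$. Write
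\[
L_e=|Z_b-Z_a|,\qquad\bd_{ab}=(Z_b-Z_a)/L_e,\qquad F_{ab}=\tau_e\bd_{ab},\qquad P_e=P(\tau_e).
\]
Let $K_e$ be the symmetric matrix with eigenvalue $P_e/(L_eP'(\tau_e))$ on $\bd_{ab}$ and eigenvalue $\tau_e/L_e$ on the orthogonal plane.

There will be a vertex $0$, the {\it centre}, with $Z_0=0$. The other vertices are {\it joints}. The edges at the centre are {\it spokes}, and the others are {\it bars}.

To eliminate rigid motions we single out three non-collinear joints $a_1,a_2,a_3$. Let $\Pi_1=\R^3$, let $\Pi_2$ be the plane orthogonal to $Z_{a_2}-Z_{a_1}$, and let $\Pi_3$ be the line orthogonal to the plane of the three joints. A displacement $(w_a)$ of the joints is {\it supported} if $w_{a_i}\perp\Pi_i$ for $i=1,2,3$. The only supported Killing field is zero. Equivalently, forces $R_i\in\Pi_i$ acting at the $Z_{a_i}$ must all vanish if their total force and moment vanish.

Suppose there are $N$ spokes and $V_0\subset(\R^3)^N$ is a subspace. Let $V$ be the space of families $w=(w_{ab})$, indexed by the oriented edges, such that $w_0=(w_{0b})_b$ belongs to $V_0$, and $w_{ab}=w_a$ for each joint $a$, with $(w_a)$ supported. On $V$ we define
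\[
\cQ(w)=\sum_{e=ab}\big\la K_e(w_{ba}-w_{ab}),\,w_{ba}-w_{ab}\big\ra .
\]

\begin{proposition}\label{pr:frame}
Fix $C_0$ and let $t$ be small. Let $F_j=\tau_j\bd_j$, for $1\le j\le N\le C_0/t$, satisfy $\sum F_j=0$ and $t/C_0\le|\tau_j|\le C_0t$. Let $V_0\subset(\R^3)^N$ be any subspace. Then there is a connected graph as above, with at least $N$ independent cycles, whose spokes have directions $\bd_j$ and numbers $\tau_j$, and which has the following properties:
\begin{enumerate}
\item $t/C\le|\tau_e|\le Ct$ for all $e$. At each joint $a$, the directions $\bd_{ab}$ are at mutual distance at least $c$, and $\sum_bF_{ab}=0$. The constants depend only on $C_0$.
\item A supported displacement with $\la w_b-w_a,\bd_{ab}\ra=0$ on every bar is zero.
\item $\cQ$ is nondegenerate on $V$.
\item The numbers $L_e/P_e$ are linearly independent over ${\mathbb Q}$.
\end{enumerate}
\end{proposition}

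\pf {\it The graph.} By the Steinitz lemma \cite{GS}, vectors in $\R^3$ of norm at most $R$ and with sum zero can be ordered so that every partial sum has norm at most $3R$. Order the $F_j$ in this way. Make $\{1,\dots,N\}$ into a binary tree by taking a median as the root and repeating this on each side. The tree has depth $D\le C|\log t|$. Each $j$ together with its descendants forms an interval, so the sum $G_j$ of the forces over this set is $O(t)$. We write $j'$ for the parent of $j$.

Fix, once and for all, eleven quadruples of points such that no four of these $44$ points and the origin are coplanar. Assign to each $j$ one of these quadruples, and let $T_j$ be a set of four joints placed at its points. We do this so that indices at distance one or two in the tree get different quadruples, and so that no point of $T_j$ has direction within $c$ of $-\bd_j$. At each choice these conditions exclude at most $9+1$ quadruples, so the assignment exists.

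Add a joint $I_j$ at $L_j\bd_j$, joined to the centre by the $j$th spoke. Let $\cG_j$ be the complete graph on $T_j\cup\{I_j\}$, and let $\cG_j'$ be the complete graph on $T_j\cup T_{j'}$; the latter is absent if $j$ is the root. The bars are the edges of these graphs. Choose $a_1,a_2,a_3$ in the quadruple at the root.

The {\it design parameters} are the numbers $L_j\in(-c_1,c_1)$ and the positions of the joints in the $T_j$, which may vary within distance $c_1$ of the points just assigned. Here $c_1$ is small and independent of $t$. The {\it initial design} is the one with all $L_j=0$ and the original positions. Locally it is one of finitely many configurations, and this makes all our constants uniform. The directions at each joint are separated, if we give the spoke at $I_j$ the direction $-\bd_j$. A complete graph on points spanning $\R^3$ is infinitesimally rigid, which gives (2).

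{\it The tensions.} Put $\tau_e=\omega_eL_e$ on the bars. We need the resultant $\sum_b\omega_{ab}(Z_b-Z_a)$, summed over the bars at $a$, to be $F_j$ when $a=I_j$ and zero at the other joints. On a complete graph whose points span $\R^3$, any system of resultants with zero total force and moment can be realized. We always take the solution $\omega$ of least norm.

For $G\in\R^3$, let ${\sf S}_j(G)$ be the system of forces on $T_j$ of least norm with total $G$ and zero moment about the origin. On $\cG_j$ realize $F_j$ at $I_j$ together with $-{\sf S}_j(F_j)$. On $\cG_j'$ realize ${\sf S}_j(G_j)$ together with $-{\sf S}_{j'}(G_j)$. Now $G_j$ is the sum of $F_j$ and of the $G_i$ over the children $i$ of $j$, and $G_j=0$ at the root. So the sum of all these solutions has the required resultants, and it is $O(t)$.

It remains to keep the $\omega_e$ away from zero. Five points, no four of them coplanar, satisfy a relation $\sum\lambda_a=0$, $\sum\lambda_aZ_a=0$ in which the $\lambda_a$ are nonzero determinants. The numbers $\omega_{ab}=\lambda_a\lambda_b$ then have zero resultants. Run through all five-point subsets of the $\cG_j$ and $\cG_j'$. For each one add a multiple of this solution, of size $O(t)$, chosen so that its ten bars then have $|\omega_e|\geq t$ in the initial design. Every bar lies in at least one and in boundedly many such subsets. So at the end $t\le|\omega_e|\le Ct$ on every bar.

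Keep these multiples fixed as the design varies. Each $\omega_e$ is then an analytic function of boundedly many design parameters, and each parameter affects boundedly many $\omega_e$. If $c_1$ is small, (1) holds for every design with all $L_j>0$.

{\it Nondegeneracy.} Let $\cQ'$ be the part of $\cQ$ coming from the bars. We claim that in the initial design $\cQ'$ is positive definite on supported displacements. Let $\epsilon_j^2$ be the sum of $\la w_b-w_a,\bd_{ab}\ra^2$ over the edges of $\cG_j$ and $\cG_j'$, and put $\epsilon^2=\sum\epsilon_j^2$. By (\ref{eq:period}),
\begin{equation}\label{eq:Qlow}
\cQ'(w)\ \ge\ \frac{c}{|\log t|}\,\epsilon^2+\sum_{\rm bars}\omega_{ab}\,|w_b-w_a|^2 .
\end{equation}

Let $\Omega_j$ be the angular velocity of the Killing field which best approximates $w$ on $T_j$. Write $\Omega_a=\Omega_j$ for $a\in T_j\cup\{I_j\}$. By rigidity, on the edges of $\cG_j$ and $\cG_j'$ we have
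\[
w_b-w_a=\Omega_j\times(Z_b-Z_a)+O(\epsilon_j),\qquad\Omega_a=\Omega_j+O(\epsilon_j),\qquad\Omega_b=\Omega_j+O(\epsilon_j).
\]
Since $w$ is supported, $|\Omega_j|\le C\epsilon_j$ at the root. Hence $|\Omega_j|\le C\sqrt D\,\epsilon$ for all $j$. On the same edges, up to an error $O(\epsilon_j^2+|\Omega_j|\epsilon_j)$,
\[
|w_b-w_a|^2=\la\Omega_a\times(Z_a-Z_b),\Omega_a\times Z_a\ra+\la\Omega_b\times(Z_b-Z_a),\Omega_b\times Z_b\ra .
\]
Multiply by $\omega_{ab}$ and sum. The main terms add up to zero, because at every joint either the resultant vanishes or $Z_a=0$. So the last sum in (\ref{eq:Qlow}) has modulus at most
\[
Ct\sqrt{ND}\,\epsilon^2\le C(t|\log t|)^{1/2}\epsilon^2.
\]
Together with (2), this proves the claim.

The $j$th spoke contributes $L_j^{-1}\la K_j^0y_j,y_j\ra$ to $\cQ$, where $y_j=w_{I_j}-w_{0I_j}$ and $K^0_j$ is a fixed invertible matrix. The $y_j$ are independent linear functions on $V$, and $\cQ'$ is positive definite on the subspace where they all vanish. Taking the Schur complement with respect to the $y_j$, we see that (3) holds for all designs with $L_j>0$ which are close enough to the initial one. How close may depend on $t$.

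{\it Independence.} The numbers $\vartheta_e=L_e/P_e$ are analytic functions of the design, where for the $j$th spoke $L_e$ means $L_j$. We claim that these functions are linearly independent over $\R$ when $t$ is small. Suppose that $\sum k_e\vartheta_e\equiv0$ with $\max|k_e|=1$.

Starting from the initial design, move a single joint $a\in T_j$ to a variable position $Z$. Only boundedly many $\vartheta_e$ change, and $\vartheta_e=L_e/2+o(1)$ uniformly. Thus $\sum_bk_{ab}|Z-Z_b|$ is constant up to $o(1)$ on the ball $|Z-Z_a|<c_1$. The points $Z_b$ are distinct, so the functions $1$ and $|Z-Z_b|$ are linearly independent on this ball, as one sees by analytic continuation to $Z_b$. Only finitely many configurations occur. Hence $k_e=o(1)$ for every bar, uniformly. Varying a single $L_j$ now shows in the same way that $k_e=o(1)$ for every spoke. This is a contradiction.

It follows that each nontrivial rational relation among the $\vartheta_e$ holds only on a set of designs of measure zero. So we may choose a design satisfying both (3) and (4). \qed

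\section{Matching the ends}\label{se:match}

We now prove Theorem~\ref{th:3}.

\medskip
\noindent{\bf The blocks.} Take the block of Proposition~\ref{pr:base}, and the $3N$-dimensional manifold of its deformations given by Proposition~\ref{pr:def}. The points near which $dF$ has constant rank are dense in this manifold. We replace the block by such a point, as close to it as we please. At this point put
\[
V_0=dX(\ker dF).
\]
Since $(F,X)$ is a Lagrangian immersion, $dX$ is injective on $\ker dF$, and the image of $dF$ is $V_0^\perp$.

The flux through the boundary vanishes, so $\sum F_j=0$. Apply Proposition~\ref{pr:frame} to these forces and to $V_0$. At each joint $a$ take the block of Proposition~\ref{pr:joint} with forces $F_{ab}$. All this is possible for every small $t$. We now fix $t$ so small that the central block has property (2) of Theorem~\ref{th:3} and the graph has at least $1/\e$ independent cycles. From here on, constants may depend on $t$, and $o(1)$ refers to a new parameter $m\to\infty$.

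The ends of the blocks are indexed by the oriented edges $ab$. Denote their present data by $F^0=(F_{ab}^0)$ and $X^0=(X^0_{ab})$.

At the three joints $a_i$ we temporarily relax the equation to $H-2=\varphi_{R_i}$, with $R_i\in\Pi_i$ small. Here $\varphi_R$ is a smooth function supported in the core, linear in $R$, and such that $-\int\varphi_R\,\nu=2\pi R$. One may take $\varphi_R=\chi\la R',\nu\ra$, with $\chi$ a cutoff function and $R'$ a suitable linear function of $R$. By Proposition~\ref{pr:def} the relaxed equation can be solved, and by (\ref{eq:flux}) the sum of the forces at $a_i$ is then $R_i$ to first order.

We obtain a smooth family of deformations of all the blocks, parametrized by $y\in V^\perp$ and $w\in V$, with $y$ and $w_0$ small, for which
\begin{equation}\label{eq:family}
F=F^0+y+O(|y|^2),\qquad X=X^0+w+O(|y|+|w_0|^2).
\end{equation}
For the central block this is the constant rank theorem. At a joint, $w_a$ is a translation of the whole block. By Proposition~\ref{pr:joint}, the first variations of the forces there fill out the space $\{\sum_by_{ab}=0\}$, or $\{\sum_by_{ab}\in\Pi_i\}$ if $a=a_i$. These spaces are exactly the corresponding summands of $V^\perp$.

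Finally, translate the block at $a$ by $mZ_a$. Put $\bp(F)=P(\tau)\bd$ for $F=\tau\bd$, with the sign of $\tau$ fixed. The ends $ab$ and $ba$ are asymptotic to the same Delaunay surface, with $n_e$ periods between the marked necks, if
\begin{equation}\label{eq:match}
F_{ab}+F_{ba}=0,\qquad(mZ_b+X_{ba})-(mZ_a+X_{ab})=n_e\,\bp(F_{ab}).
\end{equation}
The integers $n_e$ will be chosen below, comparable to $m$.

\medskip
\noindent{\bf Joining two ends.} Let $\ell$ be $n_e$ times the period of $\rho$. Identify the parameter cylinders of the ends $ab$ and $ba$ by $s\leftrightarrow\ell-s$, with the marked necks at $s=0$, and choose their frames compatibly. Let $f_a$ and $f_b$ be the two graph functions. In the coordinate $s$ of the end $ab$, they are $O(e^{-\delta s})$ and $O(e^{-\delta(\ell-s)})$ respectively.

Let $\chi_a$ equal $1$ for $s\le3\ell/4$ and $0$ for $s\geq3\ell/4+1$, and put $\chi_b(s)=\chi_a(\ell-s)$. Let $\lambda_a+\lambda_b=1$ be a partition of unity which switches from $\lambda_a$ to $\lambda_b$ near $s=\ell/2$. With $\cN=\cN_\tau$ the operator of the end $ab$, define
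\[
\Theta=\cN(\chi_af_a+\chi_bf_b)-\chi_a\cN(f_a)-\chi_b\cN(f_b).
\]
This is supported in $[\ell/4-1,3\ell/4+1]$. It is $O(e^{-3\delta\ell/4})$ where a cutoff function varies. In between it is bounded by the product of the local norms of $f_a$ and $f_b$, which is $O(e^{-\delta\ell})$. So $\lambda_a\Theta$ and $\lambda_b\Theta$ are $O(e^{-\delta\ell/2})$ in the $\cE^0$ norms of their respective ends. Their Lipschitz constants as functions of $(f_a,f_b,\tau)$ obey the same bound.

Since $\cH$ is a submersion, our family extends smoothly to a family of solutions in which an arbitrary small term $\zeta\in\cE^0$ is added to the mean curvature of each block. By the contraction mapping principle, for each $(y,w)$ we can arrange that $\zeta=-\lambda_a\Theta$ on every end $ab$, and that $\zeta=0$ on the cores. This $\zeta$ is continuous in $(y,w)$, and it changes (\ref{eq:family}) only by $O(e^{-cm})$.

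If (\ref{eq:match}) holds as well, then
\[
\cN(\chi_af_a+\chi_bf_b)=\Theta-\lambda_a\Theta-\lambda_b\Theta=0.
\]
So the two ends are joined by a CMC annulus.

\medskip
\noindent{\bf The matching equations.} Put $y=f/m$ and $n_eP_e=mL_e+\beta_e$, with $f$ and $\beta_e$ bounded. The derivative of $\bp$ at $F^0_{ab}$ is $(P_e/L_e)K_e^{-1}$. Write $d_{ab}=X^0_{ba}-X^0_{ab}$. After the first equation is multiplied by $m$, (\ref{eq:match}) becomes
\begin{equation}\label{eq:lin}
\begin{aligned}
f_{ab}+f_{ba}&=o(1),\\
w_{ba}-w_{ab}-K_e^{-1}f_{ab}&=\beta_e\bd_{ab}-d_{ab}+O(|w_0|^2)+o(1).
\end{aligned}
\end{equation}
There is one such pair of equations for each edge, and the error terms are continuous in $(f,w)$.

The left sides define a linear map ${\mathcal A}$ from $V^\perp\times V$ to a space of the same dimension. If ${\mathcal A}(f,w)=0$, then $f_{ab}=K_e(w_{ba}-w_{ab})$ for every oriented edge. The condition $f\in V^\perp$ then says that $w$ is in the null space of $\cQ$. By Proposition~\ref{pr:frame}(3), ${\mathcal A}$ is invertible.

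We may not simply invert ${\mathcal A}$, because $w_0$ has to be small. Instead we first find real numbers $\beta_e^*$ for which the system without error terms has a solution $(f^*,w^*)$ with $w_0^*=0$.

Put $w^*_{I_j}=-d_{0I_j}$, and $w_a^*=0$ at the other joints. On the spokes take $f^*=0$ and $\beta^*=0$; their equations then hold. On the bars put
\[
f^*_{ab}=K_e(w_b^*-w_a^*+d_{ab})+\kappa_e\bd_{ab}.
\]
By the statement dual to Proposition~\ref{pr:frame}(2), the numbers $\kappa_e$ can be chosen so that $\sum_bf^*_{ab}$ lies in $\Pi_i$ when $a=a_i$ and vanishes at the other joints. Then $f^*\in V^\perp$. As $\bd_{ab}$ is an eigenvector of $K_e$, the equations of the bars hold for suitable numbers $\beta_e^*$.

Kronecker's theorem states that if $\vartheta_1,\dots,\vartheta_n$ are linearly independent over ${\mathbb Q}$, then every ray $\{m\vartheta:m\geq m_0\}$ is dense in $\R^n/{\mathbb Z}^n$. By Proposition~\ref{pr:frame}(4), there are therefore real numbers $m\to\infty$ and integers $n_e$ such that $\beta_e\to\beta_e^*$ for all $e$. Along this sequence, (\ref{eq:lin}) reads
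\[
{\mathcal A}(f-f^*,w-w^*)=O(|w_0|^2)+o(1).
\]
Brouwer's theorem gives a solution in any sufficiently small ball about $(f^*,w^*)$, once $m$ is large.

\medskip
\noindent{\bf Removing the reactions.} We have now constructed a compact connected oriented immersed surface. Its boundary is a congruent copy of $\Gamma$ with zero flux, and on it $H-2=\sum\varphi_{R_i}$. Given a Killing field $Y$, apply (\ref{eq:flux}) to the Killing field $x\mapsto Y(x/m)$. This gives
\[
\sum_i\la R_i,Y(Z_{a_i})\ra=o(1)\,|Y|\sum_i|R_i| .
\]
Since $R_i\in\Pi_i$, it follows that all the $R_i$ vanish when $m$ is large. So the surface is CMC, and it is smooth up to the boundary by elliptic regularity.

Its genus is at least the number of independent cycles of the graph. On the core of the central block it is as close as we like to the surface of Proposition~\ref{pr:base}. A small rigid motion returns its boundary to $\Gamma$. This completes the proof of Theorem~\ref{th:3}. \qed

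\section{Application to the Plateau problem}\label{se:appl}

It remains to find balanced surfaces. The use of rapidly oscillating conormals in the next proof is the basic device of convex integration \cite{Gr}.

\begin{lemma}\label{le:init}
If $H_\Gamma>2$, then $\Gamma$ is the boundary of a balanced surface.
\end{lemma}

\pf The expression $\int_\Gamma|Y^\perp|$ is a norm on $\fm$, and $2|a_\Gamma(Y)|\le(2/H_\Gamma)\int_\Gamma|Y^\perp|$. So the function
\[
Y\longmapsto\int_\Gamma\sqrt{1+|Y^\perp|^2}+2\,a_\Gamma(Y)
\]
has a minimum on $\fm$, say at $Y_0$. The smooth normal field $\zeta=Y_0^\perp/\sqrt{1+|Y_0^\perp|^2}$ has $|\zeta|<1$. It satisfies (\ref{eq:bal}) with $H=2$ and with $\zeta$ in place of $\eta$.

Take a connected Seifert surface for $\Gamma$. Identify the normal bundle of $\Gamma$ with $\Gamma\times{\mathbb C}$ so that the outward conormal of this surface is $1$. Let $\alpha\in\R/2\pi{\mathbb Z}$ be a parameter on each component of $\Gamma$, and put
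\[
\eta_n=\frac{e^{in\sin\alpha}+\zeta}{1+\bar\zeta\,e^{in\sin\alpha}} .
\]
These are unit normal fields of winding number zero. For each integer $j\ne0$, the functions $e^{ijn\sin\alpha}$ tend weakly to zero as $n\to\infty$. Hence $\eta_n\to\zeta$ weakly, and the flux computed with $\eta_n$ tends to zero. For the same reason, the quadratic forms $\int_\Gamma\la Y,i\eta_n\ra^2$ converge to a positive definite form on $\fm$.

For $\xi\in\fm$, rotate $\eta_n$ through the angle $\la\xi,i\eta_n\ra$. As a function of $\xi$, the flux has uniformly bounded second derivatives, and its derivative at $0$ is the form just considered. So for large $n$ the flux vanishes at some $\xi_n$, with $\xi_n\to0$. The resulting field $\eta$ satisfies (\ref{eq:bal}), and $\int_\Gamma\la Y,i\eta\ra^2$ is positive definite on $\fm$.

Since $\eta$ has winding number zero, $\eta=e^{i\vartheta}$ for a smooth real function $\vartheta$. Rotate the normal discs of a thin tube about $\Gamma$ through the angle $\vartheta$, cut off in the radial direction. This carries the Seifert surface to a surface with conormal $\eta$ and normal $\pm i\eta$ along $\Gamma$, which is balanced. \qed

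\noindent{\bf Proof of Theorem~\ref{th:1}:} Nonexistence for $|H|>H_\Gamma$ follows from (\ref{eq:bal}). For existence, we may assume that $H=2$, after a dilation and, if necessary, a reversal of the orientation of $\Gamma$. Apply Theorem~\ref{th:3} to the surface of Lemma~\ref{le:init}, with $U=S$. \qed

\noindent{\bf Proof of Theorem~\ref{th:2}:} Again we may assume that $H=2$. Extend $S_0$ slightly as a smooth surface, thicken it on one side, and round the corners. The boundary of the resulting immersed solid is a closed oriented immersed surface containing $S_0$. Join its components by tubes attached outside $S_0$, and call the result $S$. This surface is balanced, because it has no boundary. Apply Theorem~\ref{th:3} with $U=S\setminus S_0$ and let $\e\to0$. The graphs over $S_0$ converge in $C^1$. They are CMC, so they converge smoothly in the interior. \qed

\begin{thebibliography}{99}

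\bibitem{BC} H. Brezis and J.-M. Coron, {\it Multiple solutions of $H$-systems and Rellich's conjecture}, Comm. Pure Appl. Math. 37 (1984).

\bibitem{CW} R. Connelly and W. Whiteley, {\it Second-order rigidity and prestress stability for tensegrity frameworks}, SIAM J. Discrete Math. 9 (1996).

\bibitem{E} J. M. Espinar, {\it The spherical cap conjecture for immersed disks}, arXiv:2609.24766.

\bibitem{GT} D. Gilbarg and N. Trudinger, {\it Elliptic partial differential equations of second order}, 2nd edition, Springer, 1983.

\bibitem{GS} V. S. Grinberg and S. V. Sevast'yanov, {\it Value of the Steinitz constant}, Funct. Anal. Appl. 14 (1980).

\bibitem{Gr} M. Gromov, {\it Partial differential relations}, Springer, 1986.

\bibitem{HS} R. Hardt and L. Simon, {\it Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979).

\bibitem{He1} E. Heinz, {\it \"Uber die Existenz einer Fl\"ache konstanter mittlerer Kr\"ummung bei vorgegebener Berandung}, Math. Ann. 127 (1954).

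\bibitem{He2} E. Heinz, {\it On the nonexistence of a surface of constant mean curvature with finite area and prescribed rectifiable boundary}, Arch. Rational Mech. Anal. 35 (1969).

\bibitem{Hi} S. Hildebrandt, {\it On the Plateau problem for surfaces of constant mean curvature}, Comm. Pure Appl. Math. 23 (1970).

\bibitem{JP} M. Jleli and F. Pacard, {\it An end-to-end construction for compact constant mean curvature surfaces}, Pacific J. Math. 221 (2005).

\bibitem{K1} N. Kapouleas, {\it Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. 131 (1990).

\bibitem{K2} N. Kapouleas, {\it Compact constant mean curvature surfaces in Euclidean three-space}, J. Differential Geom. 33 (1991).

\bibitem{K3} N. Kapouleas, {\it Doubling and desingularization constructions for minimal surfaces}, arXiv:1012.5788.

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, {\it The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. 30 (1989).

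\bibitem{KMP} R. Kusner, R. Mazzeo and D. Pollack, {\it The moduli space of complete embedded constant mean curvature surfaces}, Geom. Funct. Anal. 6 (1996).

\bibitem{MN} D. Maximo and I. Nunes, {\it Constant mean curvature disks with circular boundary}, arXiv:2609.28929.

\bibitem{MP} R. Mazzeo and F. Pacard, {\it Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. 9 (2001).

\bibitem{MPP1} R. Mazzeo, F. Pacard and D. Pollack, {\it Connected sums of constant mean curvature surfaces in Euclidean 3 space}, J. Reine Angew. Math. 536 (2001).

\bibitem{MPP2} R. Mazzeo, F. Pacard and D. Pollack, {\it The conformal theory of Alexandrov embedded constant mean curvature surfaces in $\R^3$}, arXiv:math/0110099.

\bibitem{R} J. Ratzkin, {\it An end-to-end gluing construction for surfaces of constant mean curvature}, Ph.D. thesis, University of Washington, 2001.

\bibitem{St} K. Steffen, {\it Isoperimetric inequalities and the problem of Plateau}, Math. Ann. 222 (1976).

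\bibitem{T} M. Traizet, {\it Construction of constant mean curvature $n$-noids using the DPW method}, J. Reine Angew. Math. 763 (2020).

\bibitem{W} H. Wente, {\it An existence theorem for surfaces of constant mean curvature}, J. Math. Anal. Appl. 26 (1969).

\end{thebibliography}

\end{document}
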